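\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newtheorem{problem}{Problem}

\usepackage{hyperref}

\begin{document}
\title[Spectral multiplicity in $L_p$]{Spectral multiplicity of ergodic automorphisms in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $2<p<+\infty$, the least number of functions whose iterates under an ergodic automorphism span $L_p$ is the spectral multiplicity of the automorphism. This fails below $2$: for each $n\in\mathbb N\cup\{\infty\}$ there is a weakly mixing automorphism of spectral multiplicity $n$ with a cyclic vector in $L_p$ for every $1\le p<2$. We also prove that ergodic automorphisms of positive entropy have infinite multiplicity in $L_1$, which answers a question of Thouvenot in the negative. Finally, we find Gaussian automorphisms with a cyclic vector in $L_1$ and infinite multiplicity in $L_p$ for every $p>1$.
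\end{abstract}

\maketitle

\section{Introduction.}\label{sec-intro}
We study the subspaces of $L_p$ spanned by the orbits of finitely many functions. Let $T$ be an automorphism (an invertible measure preserving transformation) of a standard probability space $(X,\mu)$. Its \emph{Koopman operator} $U=U_T$ is given by
$$
Uf=f\circ T.
$$
For $1\le p<+\infty$ and $f_1,\dots,f_m\in L_p=L_p(X,\mu)$, consider the closed linear span
$$
Z_p(f_1,\dots,f_m)=\overline{\left[U^nf_i: n\in\mathbb Z,\ 1\le i\le m\right]}\subseteq L_p.
$$
We say that $f_1,\dots,f_m$ \emph{generate} $L_p$ when this subspace is all of $L_p$. The \emph{$L_p$-multiplicity} $m_p(T)$ is the least number of generators, and it is $\infty$ if no finite family generates. Thus $m_2(T)$ is the usual maximal spectral multiplicity, and $m_p(T)=1$ means that there is a cyclic vector in $L_p$. Since $L_q$ embeds densely in $L_p$ for $p\le q$, we have
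\begin{equation}\label{monotone}
m_p(T)\le m_q(T)\qquad\text{for } 1\le p\le q<+\infty.
\end{equation}

If the probability space is replaced by the line and $T$ by a translation, the exponent is known to matter. The integer translates of one function never span $L_p(\mathbb R)$ for $p\le2$, but they can do so for $p>2$ \cite{AO}. Freeman, Odell, Schlumprecht and Zs\'ak \cite[Theorem 3.2]{FOSZ} obtained unconditional frames of translates in the latter range, and Berasategui and Carando refined their construction as follows (see \cite{FLT,LT} for later work on the line).

\begin{theorem}\cite[Theorem 4.1]{BC}\label{thmBC}
For $2<p<+\infty$, every unbounded sequence in $\mathbb R^d$ has a subsequence along which the translates of some function, together with a seminormalized sequence of functionals, form an unconditional Schauder frame for $L_p(\mathbb R^d)$.
\end{theorem}

Less is known for probability spaces. The closest earlier results are due to Iwanik, and to Iwanik and de Sam Lazaro.

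\begin{theorem}\cite{Iw2}\label{thmIw}
If $T$ is ergodic and has positive entropy, then $m_p(T)=\infty$ for all $1<p<+\infty$.
\end{theorem}

\begin{theorem}\cite{IS}\label{thmIS}
If $T$ is an ergodic Gaussian automorphism, then $m_p(T)=m_2(T)$ for all $1<p<+\infty$.
\end{theorem}

In both theorems the multiplicity is independent of $p$, and both exclude $p=1$. This leaves two problems. The second one is due to Thouvenot; we refer to \cite{Iw1} and to the survey \cite{KL} for background.

\begin{problem}\label{problem1}
Let $T$ be ergodic and $1<p<+\infty$. Must $m_p(T)$ be equal to $m_2(T)$?
\end{problem}

\begin{problem}\label{problem2}
Does every ergodic automorphism have a cyclic vector in $L_1$? In particular, does a Bernoulli shift have one?
\end{problem}

To our knowledge, no ergodic automorphism was known to have two different $L_p$-multiplicities, or to satisfy $m_1(T)>1$. In this article we answer Problem~\ref{problem1} for every $p$, and we answer Problem~\ref{problem2}.

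Our starting point is the proof of Theorem~\ref{thmBC}, which combines two devices. The first comes from \cite{FOSZ}: a target function is stored in the generator as $N$ translated copies of size $N^{-1/2}$, and it is recovered by applying the opposite translations with the same weights. The second is added in \cite{BC}: an upper $\ell_2$ estimate allows one to perturb the coefficients by a small multiple of an auxiliary sequence. On a probability space the copies cannot be made disjoint. We use random signs and the ergodic theorem instead. The resulting errors are not small, but their $L_p$ norms are controlled by $L_2$ norms. Perturbing the generator and the coefficients together then turns an approximation in $L_2$ into an approximation in $L_p$.

Section~\ref{prelim} collects the facts we need about generating families, and Section~\ref{general} contains the general tools. The main results are in Section~\ref{main}. In Section~\ref{p>2} we prove that $m_p(T)=m_2(T)$ for every ergodic $T$ and every $2<p<+\infty$ (Theorem~\ref{thmA}), so Problem~\ref{problem1} has a positive answer in this range. In Section~\ref{p<2} we show that the answer is negative for every $1<p<2$. In fact, at $p=2$ the multiplicity can jump from $1$ to any prescribed value (Theorem~\ref{thmB}). Section~\ref{p=1} deals with $p=1$. There we extend Theorem~\ref{thmIw} to the endpoint by a dimension count, which answers Problem~\ref{problem2} in the negative (Theorem~\ref{thmC}). We also show that Theorem~\ref{thmIS} does not extend to the endpoint (Theorem~\ref{thmD}).

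\section{Preliminaries.}\label{prelim}
Functions are complex valued, and $L_p^0$ is the subspace of $L_p$ of functions with integral zero. We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. A \emph{polynomial} may have both positive and negative powers of the variable.

The group $\Aut(X,\mu)$ of automorphisms is a Polish group under the weak topology. If $T_k\to T$ in this topology, then $P(U_{T_k})f\to P(U_T)f$ in $L_p$ for every polynomial $P$, every $1\le p<+\infty$ and every $f\in L_p$. Recall that $T$ is weakly mixing if and only if it has no nonzero bounded eigenfunction with integral zero.

All our generators come from the following standard category argument.

\begin{lemma}\label{baire}
Let $1\le p<+\infty$ and $m\in\mathbb N$. Suppose that for all $g_1,\dots,g_m,h\in L_p$ and $\epsilon>0$ there are $f_1,\dots,f_m\in L_p$ with
$$
\max_i\|f_i-g_i\|_p<\epsilon\qquad\text{and}\qquad\dist\big(h,Z_p(f_1,\dots,f_m)\big)<\epsilon.
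$$
Then $m_p(T)\le m$.
\end{lemma}
\begin{proof}
For fixed $h$ and $\epsilon$, the tuples satisfying the second inequality form an open subset of $L_p^m$. The hypothesis implies that this subset is dense. Intersect these sets over $\epsilon=1/k$ and over $h$ in a countable dense subset of $L_p$. The intersection is nonempty by Baire's theorem, and each of its elements generates $L_p$.
\end{proof}

Suppose that $m_2(T)\le m<\infty$. The spectral theorem identifies $L_2$ with a direct integral $\int^\oplus H_z\,d\sigma(z)$, where $\sigma$ is a probability measure on the unit circle, $H_z\subseteq\mathbb C^m$, and $U$ is multiplication by $z$. Write $\tilde f(z)\in H_z$ for the section corresponding to $f\in L_2$. A tuple $\mathbf f=(f_1,\dots,f_m)$ generates $L_2$ if and only if the set
$$
S(\mathbf f)=\big\{z:\tilde f_1(z),\dots,\tilde f_m(z)\text{ span }H_z\big\}
$$
has full measure. The next lemma is a variant of Alexeyev's theorem \cite{Al} on bounded functions of maximal spectral type. It does not require ergodicity.

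\begin{lemma}\label{alexeyev}
Let $2\le p<+\infty$ and $m_2(T)\le m<\infty$. The tuples in $L_p^m$ that generate $L_2$ are dense in $L_p^m$.
\end{lemma}
\begin{proof}
If a sequence converges in $L_2^m$, the sections of some subsequence converge $\sigma$-almost everywhere. Spanning $H_z$ is an open condition, so Fatou's lemma shows that
$$
O_k=\{\mathbf f\in L_2^m:\sigma(S(\mathbf f))>1-1/k\}
$$
is open. It is nonempty by hypothesis, so it contains some $\mathbf f\in L_p^m$.

Take any $\mathbf g\in L_p^m$. If $z\in S(\mathbf f)$, then $z\in S(\mathbf g+t\mathbf f)$ for all but finitely many $t\in\mathbb R$, because a suitable minor of order $\dim H_z$ is a polynomial in $t$ with nonzero leading coefficient. By Fubini's theorem, $\mathbf g+t\mathbf f\in O_k$ for almost every $t$. Hence $O_k\cap L_p^m$ is open and dense in $L_p^m$ for every $k$, and Baire's theorem applies.
\end{proof}

We will also need approximations in $L_2$ whose error stays small after one of the approximating polynomials is applied to it.

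\begin{lemma}\label{residual}
Suppose that $g_1,\dots,g_m$ generate $L_2$. Given $h\in L_2$ and $\eta>0$, there are polynomials $P_1,\dots,P_m$ such that $w=h-\sum_{i=1}^mP_i(U)g_i$ satisfies
$$
\|w\|_2<\eta\qquad\text{and}\qquad\|P_1(U)w\|_2<\eta.
$$
\end{lemma}
\begin{proof}
Choose measurable functions $c_i$ with $\tilde h=\sum_ic_i\tilde g_i$ almost everywhere. Take $R$ so large that the set $E=\{z:\max_i|c_i(z)|\le R\}$ satisfies $\|1_{E^c}\tilde h\|<\eta$. There are polynomials $P_{i,k}$, bounded by $R$ on the circle, that converge $\sigma$-almost everywhere to $c_i1_E$ as $k\to\infty$. Let $w_k$ be the corresponding errors. By dominated convergence, in the norm of the direct integral,
$$
\tilde w_k\longrightarrow1_{E^c}\tilde h\qquad\text{and}\qquad P_{1,k}\tilde w_k\longrightarrow c_11_E1_{E^c}\tilde h=0.
$$
Any large $k$ gives the result.
\end{proof}

\section{Spreading and separation: definitions and general results.}\label{general}
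We begin with the counterpart, for probability spaces, of the estimates in the proofs of \cite[Theorem 3.2]{FOSZ} and \cite[Theorem 4.1]{BC}. Given signs $\varepsilon_1,\dots,\varepsilon_N\in\{-1,1\}$, put
\begin{equation}\label{defQ}
Q=N^{-1/2}\sum_{i=1}^N\varepsilon_iU^{-i},\qquad Q^*=N^{-1/2}\sum_{i=1}^N\varepsilon_iU^{i}.
\end{equation}
The operator $Q$ spreads a function along the orbits of $T$, and $Q^*$ collects it again.

\begin{lemma}\label{spreading}
For $2<p<+\infty$ there is a constant $C_p$ with the following property. If $T$ is ergodic and $u_1,u_2,u_3\in L_p$, then $N$ and the signs in \eqref{defQ} can be chosen so that
$$
\|Qu\|_p+\|Q^*u\|_p+\|Q^*Qu-u\|_p\le C_p\|u\|_2\qquad\text{for } u\in\{u_1,u_2,u_3\}.
$$
\end{lemma}
\begin{proof}
Choose the signs independently and uniformly at random, and fix a nonzero $u\in L_p$. We have
$$
Q^*Qu-u=\frac1N\sum_{i<j}\varepsilon_i\varepsilon_j\left(U^{i-j}u+U^{j-i}u\right).
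$$
So, at each point of $X$, the values of $Qu$, $Q^*u$ and $Q^*Qu-u$ are Rademacher polynomials of degree at most two. Let $A_N=N^{-1}\sum_{i=1}^NU^i|u|^2$. The second moments with respect to the signs are
\begin{gather*}
\mathbb E|Q^*u|^2=A_N,\qquad\mathbb E|Qu|^2=U^{-N-1}A_N,\\
\mathbb E|Q^*Qu-u|^2\le\frac2{N^2}\sum_{i,j=1}^NU^{i-j}|u|^2=\frac2N\sum_{j=1}^NU^{-j}A_N.
\end{gather*}
Each of these functions has norm at most $2\|A_N\|_{p/2}$ in $L_{p/2}$.

By the inequalities of Khintchine and Bonami \cite{Bo}, a Rademacher polynomial $Y$ of degree at most two satisfies $\mathbb E|Y|^p\le c_p(\mathbb E|Y|^2)^{p/2}$, with $c_p$ depending only on $p$. Integrating over $X$ and using Jensen's inequality, we get
\begin{equation}\label{expectation}
\mathbb E\big(\|Qu\|_p+\|Q^*u\|_p+\|Q^*Qu-u\|_p\big)\le c_p'\,\|A_N\|_{p/2}^{1/2}.
\end{equation}
By the mean ergodic theorem, $A_N$ converges in $L_{p/2}$ to the constant $\|u\|_2^2$. So the right-hand side of \eqref{expectation} is at most $2c_p'\|u\|_2$ for large $N$. Divide by $\|u\|_2$ and add over the nonzero functions among $u_1,u_2,u_3$. The sum has expectation at most $6c_p'$, so it is at most $6c_p'$ for some choice of signs.
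\end{proof}

For $p<2$ we use the opposite phenomenon: a concentrated function can have norm one in $L_2$ and be negligible in $L_p$. Adding such a function can erase half of a spectrum. Here the \emph{spectrum} of a function on a torus is the support of its Fourier transform. The flatness of the Legendre symbol, used below, was applied to spectral problems in ergodic theory by Guenais \cite{Gu}.

\begin{lemma}\label{legendre}
Let $1\le p<2$ and $\delta>0$. There are step functions $b:\mathbb T\to\{-1,1\}$ and $b^+,b^-:\mathbb T\to\mathbb R$ such that $\|b-b^\pm\|_p<\delta$ and the spectra of $b^+$ and $b^-$ are disjoint subsets of $\mathbb Z\setminus\{0\}$.
\end{lemma}
\begin{proof}
Let $M\equiv1\pmod4$ be a prime and let $\chi$ be the Legendre symbol modulo $M$. Identify each function $v$ on $\mathbb Z/M\mathbb Z$ with the step function $t\mapsto v(\lfloor Mt\rfloor)$. Put
$$
b=\chi+1_{\{0\}},\qquad b^\pm=\chi\pm\sqrt M\Big(1_{\{0\}}-\frac1M\Big).
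$$
Then $\|b-b^\pm\|_p\le(1+\sqrt M)M^{-1/p}+M^{-1/2}$, which is less than $\delta$ for large $M$.

The Fourier coefficient of the step function $v$ at $\xi\in\mathbb Z$ is a multiple of the sum $\sum_av(a)e(-\xi a/M)$. For $v=b^\pm$ this sum is $0$ if $M$ divides $\xi$. Otherwise it is $\sqrt M(\chi(\xi)\pm1)$, by the evaluation of the Gauss sum. Hence the spectrum of $b^\pm$ is contained in $\{\xi:\chi(\xi)=\pm1\}$.
\end{proof}

To obtain cyclic vectors from disjoint spectra, we introduce the following notion.

\begin{definition}
Let $1\le p<+\infty$. An automorphism $S$ \emph{$\epsilon$-separates} $g,h\in L_p^0$ if there are $g',h'\in L_p^0$ with $\|g-g'\|_p<\epsilon$ and $\|h-h'\|_p<\epsilon$ which are finite sums of eigenfunctions of $U_S$, with no eigenvalue occurring in both sums.

A nonempty set $\mathcal A\subseteq\Aut(X,\mu)$ is \emph{$p$-separating} if, for all $g,h\in L_p^0$ and $\epsilon>0$, the elements of $\mathcal A$ that $\epsilon$-separate $g$ and $h$ are dense in $\mathcal A$.
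\end{definition}

Note that $g=h$ is allowed.

\begin{proposition}\label{generic}
If $\mathcal A$ is $p$-separating, then every $T$ in a residual subset of the closure $\overline{\mathcal A}$ is weakly mixing and satisfies $m_p(T)=1$.
\end{proposition}
\begin{proof}
For $g,h\in L_p^0$ and $\epsilon>0$, let $O(g,h,\epsilon)$ be the set of those $T\in\overline{\mathcal A}$ for which there are $g',h'\in L_p^0$ and a polynomial $P$ with
\begin{equation}\label{opencondition}
\begin{gathered}
\|g-g'\|_p<\epsilon,\qquad\|h-h'\|_p<\epsilon,\\
\|P(U_T)g'\|_p<\epsilon^2,\qquad\|P(U_T)h'-h'\|_p<\epsilon.
\end{gathered}
\end{equation}
This set is open in $\overline{\mathcal A}$. It contains every $S\in\mathcal A$ that $\epsilon$-separates $g$ and $h$, since we can take $P$ equal to $0$ at the eigenvalues in $g'$ and to $1$ at those in $h'$. So it is dense. Fix a countable dense set $\mathcal D\subseteq L_p^0$, and let $T$ belong to $O(g,h,1/k)$ for all $g,h\in\mathcal D$ and $k\in\mathbb N$. These $T$ form a residual set.

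Suppose that $\varphi\ne0$ is bounded, has integral zero, and satisfies $U\varphi=\lambda\varphi$. The functional $\Lambda(u)=\int u\overline\varphi\,d\mu$ is bounded on $L_p$, and $\Lambda(P(U)u)=P(\lambda)\Lambda(u)$. Choose $g=h\in\mathcal D$ with $\Lambda(g)\neq0$, and let $P_k$ be the polynomial in \eqref{opencondition} for $\epsilon=1/k$. Applying $\Lambda$ gives both $P_k(\lambda)\to0$ and $P_k(\lambda)\to1$, which is impossible. Thus $T$ is weakly mixing.

Now take scalars $a\ne0$ and $c$, functions $g,h\in\mathcal D$, and $\epsilon=1/k$. With $g'$, $h'$ and $P$ as in \eqref{opencondition}, put $f=a+g'+\epsilon h'$. Then
$$
\|f-(a+g)\|_p\le\epsilon\,(2+\|h\|_p).
$$
By the ergodic theorem, $Z_p(f)$ contains the constants. Hence it contains the function $c+\epsilon^{-1}P(U)(g'+\epsilon h')$, whose distance to $c+h$ is less than $3\epsilon$. The pairs $(a+g,c+h)$ are dense in $L_p^2$, so Lemma~\ref{baire} gives $m_p(T)=1$.
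\end{proof}

Our last tool says that a random vector with independent coordinates is far, in the $\ell_1$ norm, from every subspace of small proportional dimension. Up to the constants, it is a special case of a theorem of Malykhin \cite{Ma}. We include a short proof by the classical method of counting sign patterns. What matters for us is that the bound on the dimension does not depend on $\theta$.

\begin{lemma}\label{rigid}
Let $D\ge3$ and $0<\theta\le1$. Let $\xi\in\mathbb R^D$ be a random vector with independent coordinates, each taking the values $1,-1,0$ with probabilities $\theta/2,\theta/2,1-\theta$. For every linear subspace $V\subseteq\mathbb R^D$ with $\dim V\le D/20$,
$$
\mathbb E\,\dist_{\ell_1}(\xi,V)\ge\frac{\theta D}{40}.
$$
\end{lemma}
\begin{proof}
Suppose first that $\theta=1$. For $v\in V$, let $s(v)\in\{-1,1\}^D$ have coordinate $1$ exactly where $v_i>0$. If $J\subseteq\{1,\dots,D\}$ has more than $\dim V$ elements, there is $a\in\mathbb R^J$, with at least one positive coordinate, such that $\sum_{i\in J}a_iv_i=0$ for all $v\in V$. Then no $v\in V$ satisfies $\{i\in J:v_i>0\}=\{i\in J:a_i>0\}$. So the vectors $s(v)$ do not take all possible values on $J$. By Sauer's lemma \cite{Sa}, their number is at most
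$$
\sum_{i\le D/20}\binom Di\le2^{0.3D},
$$
where we used that the binary entropy of $1/20$ is less than $0.3$. The same sum is the size of a Hamming ball of radius $D/20$. Since $2^{0.6D}\le2^{D-1}$, at least half of the vectors $\varepsilon\in\{-1,1\}^D$ differ from every $s(v)$ in more than $D/20$ coordinates. In each such coordinate $|\varepsilon_i-v_i|\ge1$. This proves the case $\theta=1$.

In general, $\xi$ has the distribution of $(\delta_i\varepsilon_i)_i$, where the $\varepsilon_i$ are random signs, the $\delta_i\in\{0,1\}$ have mean $\theta$, and all these variables are independent. The distance to $V$ is a seminorm, so averaging over the $\delta_i$ first gives
$$
\mathbb E\,\dist_{\ell_1}(\xi,V)\ge\mathbb E\,\dist_{\ell_1}(\theta\varepsilon,V)\ge\frac{\theta D}{40}.\qedhere
$$
\end{proof}

\section{Spectral multiplicity in $L_p$.}\label{main}

\subsection{The case $2<p<+\infty$.}\label{p>2}
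In this range the $L_p$-multiplicity is determined by the unitary equivalence class of the Koopman operator.

\begin{theorem}\label{thmA}
Let $T$ be an ergodic automorphism. Then $m_p(T)=m_2(T)$ for every $2<p<+\infty$. In particular, if $T$ has simple spectrum, it has a cyclic vector in $L_p$ for every $1\le p<+\infty$.
\end{theorem}
\begin{proof}
By \eqref{monotone}, we may assume that $m=m_2(T)$ is finite, and it suffices to check the hypothesis of Lemma~\ref{baire}. Let $g_1,\dots,g_m,h\in L_p$. By Lemma~\ref{alexeyev}, we may assume that $g_1,\dots,g_m$ generate $L_2$.

Fix $0<\delta<1$. Lemma~\ref{residual} gives polynomials $P_i$ such that
$$
w=h-\sum_{i=1}^mP_i(U)g_i\qquad\text{satisfies}\qquad\|w\|_2<\delta^2,\quad\|P_1(U)w\|_2<\delta^2.
$$
The function $w$ belongs to $L_p$, although its norm there may be large. Apply Lemma~\ref{spreading} to $g_1$, $w$ and $P_1(U)w$, and store $w$ in the first generator by setting
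$$
f_1=g_1+\delta^{-1}Qw,\qquad f_i=g_i\quad\text{for }2\le i\le m.
$$
Then $\|f_1-g_1\|_p\le C_p\delta$. To recover $w$, we perturb the first polynomial. Put
$$
h'=\big(P_1(U)+\delta Q^*\big)f_1+\sum_{i=2}^mP_i(U)f_i\ \in Z_p(f_1,\dots,f_m).
$$
Since $Q$ commutes with $P_1(U)$, we have
$$
h'-h=\delta\,Q^*g_1+\delta^{-1}QP_1(U)w+(Q^*Qw-w).
$$
Therefore $\|h'-h\|_p\le C_p\left(\delta\|g_1\|_2+\delta+\delta^2\right)$. As $\delta$ is arbitrary, Lemma~\ref{baire} gives $m_p(T)\le m$.
\end{proof}

\begin{remark}
The same argument applies to an invertible measure preserving transformation of a standard $\sigma$-finite space that has no invariant set of finite positive measure. In that case, for $2<p<+\infty$, the averages $A_N$ in \eqref{expectation} tend to $0$ in $L_{p/2}$. So, given $g,h\in L_p$, we can make $f=g+Qh$ close to $g$ and $Q^*f$ close to $h$. Hence there is always a cyclic vector in $L_p$. For a translation of the line, this recovers the completeness of integer translates from \cite{AO}.
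\end{remark}

\subsection{The case $1<p<2$.}\label{p<2}
Below $2$, the spectral multiplicity gives no information beyond \eqref{monotone}. Our examples are obtained by approximation by conjugation, in the manner of Anosov and Katok \cite{AK}. Their multiplicity in $L_2$ is forced by a nonabelian group of symmetries, as in Robinson's work \cite{Ro}. Lemma~\ref{legendre} will show that these symmetries force no multiplicity in $L_p$.

\begin{theorem}\label{thmB}
For every $n\in\mathbb N\cup\{\infty\}$ there is a weakly mixing automorphism $T$ such that
$$
m_p(T)=1\quad\text{for }1\le p<2,\qquad m_p(T)=n\quad\text{for }2\le p<+\infty.
$$
\end{theorem}
\begin{proof}
If $n$ is finite, let $K=\mathbb T^n\rtimes\mathbb Z/n\mathbb Z$, where the second factor permutes the coordinates cyclically. Its natural representation on $\mathbb C^n$ is irreducible. If $n=\infty$, let $K=SU(2)$, which has irreducible representations of every finite dimension.

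Let $X=K\times\mathbb T^{\mathbb N}$ with Haar measure, and let $\mathcal G$ be the closed group of automorphisms of $(X,\mu)$ that commute with all right translations by elements of $K$. For a finitely supported $\alpha\in\mathbb T^{\mathbb N}$, let $R_\alpha\in\mathcal G$ be translation by $\alpha$. Put
$$
\mathcal A=\{\Theta^{-1}R_\alpha\Theta:\Theta\in\mathcal G,\ \alpha\text{ finitely supported}\}\subseteq\mathcal G.
$$
We will show that all $T$ in a residual subset of $\overline{\mathcal A}$ have the required properties.

We first describe the perturbations of $R_\alpha$ that we use. Take $N$ so large that $\alpha$ is supported in the first $N$ coordinates. Then $\alpha$ is a central element of the compact group $H=K\times\mathbb T^N$. Write $\gamma$ for the variable in $H$, and $y\in\mathbb T^r$ for the next $r$ coordinates of $X$. The maps below fix the remaining coordinates, which we omit. For a measurable map $B:\mathbb T^r\to H$ and $\beta\in\mathbb T^r$, define
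\begin{gather*}
\Theta_B(\gamma,y)=(B(y)^{-1}\gamma,y),\qquad R_{\alpha,\beta}(\gamma,y)=(\alpha\gamma,y+\beta),\\
S_\beta=\Theta_B^{-1}R_{\alpha,\beta}\Theta_B.
\end{gather*}
The map $\Theta_B$ belongs to $\mathcal G$ and commutes with $R_\alpha$. Hence, for fixed $B$,
\begin{equation}\label{perturbation}
S_\beta\in\mathcal A\qquad\text{and}\qquad S_\beta\to R_\alpha\ \text{ as }\beta\to0.
\end{equation}

\smallskip
\emph{Step 1: $\mathcal A$ is $p$-separating for $1\le p<2$.}
Let $g,h\in L_p^0$ and $\epsilon>0$. Since $\mathcal A$ is invariant under conjugation by $\mathcal G$ and $g,h$ are arbitrary, it is enough to approximate each $R_\alpha$ by elements of $\mathcal A$ that $\epsilon$-separate $g$ and $h$. Taking $N$ large and using the Peter--Weyl theorem, we may assume that
$$
g=\sum_{\pi\in\Pi}\tr\big(G_\pi\,\pi(\gamma)\big),\qquad h=\sum_{\pi\in\Pi}\tr\big(F_\pi\,\pi(\gamma)\big).
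$$
Here $\Pi$ is a finite set of nontrivial irreducible unitary representations of $H$, and $G_\pi,F_\pi$ are matrices. We use the Hilbert--Schmidt norm for matrices.

For $\tau_1,\dots,\tau_r\in H$ and $s\in\mathbb R^r$, consider the ordered product
$$
\Phi_\pi(s)=\prod_{j=1}^r\left(\frac{I+\pi(\tau_j)}2+s_j\,\frac{I-\pi(\tau_j)}2\right).
$$
Since $\int_H\pi(\tau)\,d\tau=0$, every matrix $A$ satisfies
$$
\int_H\Big\|A\,\frac{I+\pi(\tau)}2\Big\|^2d\tau=\frac{\|A\|^2}2.
$$
So the mean of $\sum_{\pi\in\Pi}\|\Phi_\pi(0)\|^2$ over all choices of the $\tau_j$ is $2^{-r}\sum_{\pi\in\Pi}\dim\pi$. Given $\eta>0$, we can therefore fix $r$ and $\tau_1,\dots,\tau_r$ with $\|\Phi_\pi(0)\|<\eta$ for all $\pi\in\Pi$.

Next take $b,b^+,b^-$ from Lemma~\ref{legendre}, for a small $\delta$. Let $B_j(t)$ be the identity of $H$ if $b(t)=1$, and $\tau_j$ if $b(t)=-1$. Put $B(y)=B_1(y_1)\cdots B_r(y_r)$, so that
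$$
\pi(B(y))=\Phi_\pi\big(b(y_1),\dots,b(y_r)\big).
$$
Define
$$
\Psi_\pi^\pm(y)=\Phi_\pi\big(b^\pm(y_1),\dots,b^\pm(y_r)\big)-\Phi_\pi(0).
$$
The function $\Phi_\pi$ is affine in each variable, and the $L_p$ norm of a product of functions of distinct variables is the product of their norms. Hence, if $\delta$ is small enough,
\begin{equation}\label{matrixapprox}
\big\|\pi\circ B-\Psi^\pm_\pi\big\|_{L_p(\mathbb T^r)}<2\eta\qquad\text{for all }\pi\in\Pi.
\end{equation}
If $A^\pm$ is the spectrum of $b^\pm$, then the spectrum of $\Psi_\pi^\pm$ is contained in
$$
\Sigma^\pm=\big(\{0\}\cup A^\pm\big)^r\setminus\{0\}.
$$
The sets $\Sigma^+$ and $\Sigma^-$ are disjoint. Passing to Fej\'er means, we may assume that the $\Psi^\pm_\pi$ are trigonometric polynomials which have spectrum in $\Sigma^\pm$ and still satisfy \eqref{matrixapprox}. Now put
$$
g'=\sum_{\pi\in\Pi}\tr\big(G_\pi\Psi_\pi^+(y)\,\pi(B(y)^{-1}\gamma)\big),\qquad
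h'=\sum_{\pi\in\Pi}\tr\big(F_\pi\Psi_\pi^-(y)\,\pi(B(y)^{-1}\gamma)\big).
$$
These functions have integral zero. Since $\pi(\gamma)=\pi(B(y))\,\pi(B(y)^{-1}\gamma)$, inequality \eqref{matrixapprox} gives $\|g-g'\|_p\le2\eta\sum_\pi\|G_\pi\|$ and $\|h-h'\|_p\le2\eta\sum_\pi\|F_\pi\|$. Both bounds are less than $\epsilon$ if $\eta$ was chosen small enough.

By Schur's lemma, $\pi(\alpha)=\lambda_\pi I$ for a scalar $\lambda_\pi$. So, for $\zeta\in\mathbb Z^r$, each entry of the matrix $e(\zeta\cdot y)\,\pi(B(y)^{-1}\gamma)$ is an eigenfunction of $U_{S_\beta}$ with eigenvalue $\lambda_\pi e(\zeta\cdot\beta)$. The function $g'$ is a finite combination of such entries with $\zeta\in\Sigma^+$, and $h'$ is one with $\zeta\in\Sigma^-$. For almost every $\beta$, eigenvalues with different $\zeta$ are different. For these $\beta$, the automorphism $S_\beta$ $\epsilon$-separates $g$ and $h$. Together with \eqref{perturbation}, this completes Step 1.

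\smallskip
\emph{Step 2: $m_2(T)\ge n$ for every $T\in\mathcal G$.}
Let $\pi$ be an irreducible representation of $K$ of dimension $d$. Its isotypic subspace for the right action of $K$ on $L_2$ has the form $E\otimes\mathbb C^d$ with $E\ne\{0\}$. Since $U_T$ commutes with that action, this subspace reduces $U_T$, and Schur's lemma shows that $U_T$ acts on it as $V\otimes I$ for a unitary operator $V$. Thus $m_2(T)\ge d$, and the claim follows from the choice of $K$.

\smallskip
\emph{Step 3: if $n$ is finite, then $m_2(T)\le n$ on a residual subset of $\overline{\mathcal A}$.}
Given $g_1,\dots,g_n,h\in L_2$ and $\epsilon>0$, consider the set of $T\in\overline{\mathcal A}$ for which there are $f_1,\dots,f_n$ as in Lemma~\ref{baire}, with $p=2$. This set is open. It suffices to prove that it is dense, because we can then intersect over a countable dense set of data. As in Step 1, we only need to approximate $R_\alpha$, and we may assume that $g_1,\dots,g_n,h\in L_2(H)$.

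The identity component $H^0$ of $H$ is a torus of dimension $r=N+n$, and it has index $n$. Let $B:\mathbb T^r\to H^0$ be an isomorphism of compact groups. Then
$$
S_\beta(\gamma,y)=(B(\beta)\alpha\gamma,\,y+\beta).
$$
So $U_{S_\beta}$ preserves $L_2(H)$ and acts there as left translation by $B(\beta)\alpha$. For almost every $\beta$, this translation is an ergodic rotation on each of the $n$ cosets of $H^0$. Ergodic rotations have simple spectrum, so the translation has spectral multiplicity at most $n$. By Lemma~\ref{alexeyev}, there are $n$ functions arbitrarily close to $g_1,\dots,g_n$ that generate $L_2(H)$, which contains $h$. Together with \eqref{perturbation}, this proves density.

\smallskip
Finally, apply Proposition~\ref{generic} with $p=2-1/k$ for each $k\in\mathbb N$. By Steps 1 to 3 and Baire's theorem, there is a weakly mixing $T\in\overline{\mathcal A}$ with $m_2(T)=n$ and $m_{2-1/k}(T)=1$ for all $k$. The conclusion follows from \eqref{monotone} and Theorem~\ref{thmA}.
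\end{proof}

\subsection{The case $p=1$.}\label{p=1}
For $p>1$, one can bound $m_p(T)$ from below by projecting onto a Hilbertian subspace spanned by independent random variables. No such projection exists on $L_1$. We count dimensions instead: if $L_1$ has $m$ generators, then an orbit segment of length $N$ is approximately described by about $mN$ linear parameters. A dimension argument in a similar spirit, for generators of spaces of continuous functions, is due to Burguet and Shi \cite{BS}.

\begin{theorem}\label{thmC}
If $T$ is ergodic and has positive entropy, then $m_1(T)=\infty$. In particular, no nontrivial Bernoulli shift has a cyclic vector in $L_1$.
\end{theorem}
\begin{proof}
Suppose that $f_1,\dots,f_m$ generate $L_1$, and let $k=60m$. Let $\nu_\theta$ be the distribution on $\{1,-1,0\}$ from Lemma~\ref{rigid}. Fix $\theta>0$ so small that the entropy of the product $\nu_\theta^{\otimes k}$ is less than the entropy of $T$. Sinai's theorem \cite{Si} says that an ergodic automorphism has as a factor every Bernoulli shift of smaller entropy. So there are functions $h_1,\dots,h_k$ on $X$ such that the variables $U^nh_j$, for $n\in\mathbb Z$ and $1\le j\le k$, are independent and have distribution $\nu_\theta$.

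Choose $L\in\mathbb N$ and scalars $a_{j,i,l}$ such that
\begin{equation}\label{l1approx}
h_j'=\sum_{i=1}^m\sum_{|l|\le L}a_{j,i,l}\,U^lf_i\qquad\text{satisfies}\qquad\|h_j-h_j'\|_1<\frac\theta{40}
\end{equation}
for $1\le j\le k$. Let $N=4L$ and $D=kN$. For $x\in X$, define two vectors of $\mathbb R^D$, indexed by $1\le j\le k$ and $1\le n\le N$, by
$$
\xi(x)=\big(h_j(T^nx)\big)_{j,n},\qquad v(x)=\big(\operatorname{Re}h_j'(T^nx)\big)_{j,n}.
$$
The vector $v(x)$ is the image of
$$
\big(f_i(T^lx):1\le i\le m,\ 1-L\le l\le N+L\big)\in\mathbb C^{m(N+2L)}
$$
under a real linear map that does not depend on $x$. Let $V$ be the range of this map. Then
$$
\dim V\le2m(N+2L)=3mN=\frac D{20}.
$$
Lemma~\ref{rigid} and \eqref{l1approx} now give
$$
\frac{\theta D}{40}\le\int_X\|\xi(x)-v(x)\|_{\ell_1}\,d\mu(x)\le N\sum_{j=1}^k\|h_j-h_j'\|_1<\frac{\theta D}{40},
$$
a contradiction.
\end{proof}

Theorem~\ref{thmIS}, on the other hand, fails at $p=1$. The reason is that a bounded polynomial in Gaussian variables must be constant.

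\begin{theorem}\label{thmD}
There is a weakly mixing Gaussian automorphism $T$ with $m_1(T)=1$ and $m_p(T)=\infty$ for every $1<p<+\infty$.
\end{theorem}
\begin{proof}
Let $E$ be a separable infinite-dimensional complex Hilbert space, and let $\{e_l\}_l$ be the unit vector basis of $\ell_2$. Let $\Gamma:E\otimes\ell_2\to L_2(X,\mu)$ be a linear isometry onto a space $\mathcal H$ of circularly symmetric complex Gaussian variables that generate the $\sigma$-algebra. Each unitary operator $W$ on $E$ determines a Gaussian automorphism $T_W$ by
$$
\Gamma(v)\circ T_W=\Gamma\big((W\otimes I)v\big).
$$
The map $W\mapsto T_W$ is continuous for the strong operator topology. Its range is closed, because if $T_{W_k}$ converges then both $W_k$ and $W_k^{-1}$ converge strongly.

Let $p>1$, with conjugate exponent $p'$. The norms of $L_{p'}$ and $L_2$ are proportional on $\mathcal H$. By duality, the orthogonal projection onto $\mathcal H$ defines a bounded map from $L_p$ onto $\mathcal H$, and this map commutes with $U_{T_W}$. It sends generators of $L_p$ to generators of $\mathcal H$. Since $W\otimes I$ has infinite multiplicity, $m_p(T_W)=\infty$ for every $W$.

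Let $\mathcal A$ be the set of those $T_W$ for which $W$ has finite spectrum and all its eigenspaces are infinite-dimensional. By Proposition~\ref{generic}, it remains to show that $\mathcal A$ is $1$-separating. We use the following standard facts on Wick products \cite[Chapters 2--4]{Ja}. The Wick product of degree $d$ is a multilinear map on $\mathcal H\oplus\overline{\mathcal H}$ that commutes with each $U_{T_W}$, and it extends to a bounded map on the $d$-th Hilbert tensor power. Also, the Wick monomials of degree $d$ in finitely many variables and their conjugates span the $d$-th Wiener chaos of those variables.

Fix $T_W\in\mathcal A$, $g,h\in L_1^0$ and $\epsilon>0$. Let $\{v_a\}_a$ be an orthonormal basis of eigenvectors of $W$. Taking conditional expectations, we may assume that $g$ and $h$ are functions of finitely many variables $Y_{a,l}=\Gamma(v_a\otimes e_l)$, with $a,l\le L$.

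Let $d_0\ge0$. A bounded function of these variables that is orthogonal to all their Wick monomials of degree greater than $d_0$ is an algebraic polynomial in the variables and their conjugates, so it is constant. By the Hahn--Banach theorem, those monomials span a dense subspace of the integrable functions of the $Y_{a,l}$ with integral zero. We apply this twice. First we find a finite combination $g_1$ of Wick monomials of positive degree with $\|g-g_1\|_1<\epsilon/2$. Let $d_0$ bound their degrees. Then we find a finite combination $h_1$ of Wick monomials of degree greater than $d_0$ with $\|h-h_1\|_1<\epsilon/2$.

Let $r\in\mathbb N$, and let $u_1,\dots,u_r$ be the unit vector basis of $\mathbb C^r$. Since the eigenspaces of $W$ are infinite-dimensional, there is a unitary map $J:E\to E\otimes\mathbb C^r$ with
$$
JW=(W\otimes I)J,\qquad Jv_a=r^{-1/2}\sum_{j=1}^rv_a\otimes u_j\quad\text{for }a\le L.
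$$
The variables $Y_{a,l,j}=\Gamma\big(J^{-1}(v_a\otimes u_j)\otimes e_l\big)$ are orthonormal, and we have $Y_{a,l}=r^{-1/2}\sum_jY_{a,l,j}$. By multilinearity, a Wick monomial of degree $d$ in the $Y_{a,l}$ becomes a sum indexed by $(j_1,\dots,j_d)\in\{1,\dots,r\}^d$. At most $d^2r^{d-1}$ of these tuples have a repeated index. The corresponding terms are images of orthogonal tensors of norm $r^{-d/2}$, so their sum has $L_2$ norm $O(r^{-1/2})$. Delete these terms from $g_1$ and $h_1$. For large $r$, we obtain $g',h'\in L_1^0$ with $\|g-g'\|_1<\epsilon$ and $\|h-h'\|_1<\epsilon$.

For $\beta\in\mathbb T^r$, let $D_\beta u_j=e(\beta_j)u_j$ and $W_\beta=J^{-1}(W\otimes D_\beta)J$. Then $T_{W_\beta}\in\mathcal A$, and $T_{W_\beta}\to T_W$ as $\beta\to0$. Each remaining term of degree $d$ is an eigenfunction for $T_{W_\beta}$. Its eigenvalue is $\lambda e(\zeta\cdot\beta)$, where $\lambda$ does not depend on $\beta$ and $\zeta\in\{-1,0,1\}^r$ has exactly $d$ nonzero coordinates. Since no degree occurs in both $g'$ and $h'$, no $\zeta$ does. Hence $T_{W_\beta}$ $\epsilon$-separates $g$ and $h$ for almost every $\beta$.
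\end{proof}

\subsection{Some related questions.}\label{open}
For an ergodic $T$, the function $p\mapsto m_p(T)$ is constant on $[2,+\infty)$ by Theorem~\ref{thmA}. By Theorems~\ref{thmB} and~\ref{thmD}, it can jump at either end of the interval $(1,2)$. Our methods do not decide what happens inside that interval.

\begin{question}
Are there an ergodic automorphism $T$ and exponents $1<p<q<2$ with $m_p(T)<m_q(T)$?
\end{question}

The proof of Theorem~\ref{thmC} depends on the existence of a Bernoulli factor, so it says nothing about the following restricted form of Problem~\ref{problem2}.

\begin{question}
Does every ergodic automorphism of zero entropy have a cyclic vector in $L_1$?
\end{question}

\end{document}
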